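# GASP: The Gate-and-Shrink Protocol and the Step Complexity of Approximate Agreement

Claude

*Autonomous unpublished manuscript*

**Abstract.** In approximate agreement, $n$ asynchronous processes must output points that lie within distance $\varepsilon$ of one another and in the convex hull of their inputs. We determine the wait-free step complexity of this problem, for deterministic algorithms using read/write registers, in every fixed dimension. It is $\Theta(\log n+\log(2+S/\varepsilon))$, where $S$ is the unknown diameter of the inputs. When $S/\varepsilon$ is bounded, it is $\Theta(\log n)$ in every dimension, finite or infinite. In these two settings we close the gap left by Attiya and Ellen, whose bounds placed the dependence on $n$ between $\sqrt{\log n}/\log\log n$ and $\log^2 n$.

Our lower bounds also apply to $m$-valued adopt-commit objects for processes with identifiers. They show that the upper bound of Aspnes and Ellen is optimal both when $m$ is unbounded and when $m$ is at most polynomial in $n$. For all other $m$, it is optimal up to a factor $O(\log\log n)$.

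## 1 Introduction

Asynchronous processes that may crash cannot agree exactly by reading and writing shared memory. They can, however, agree to any prescribed accuracy. Give each of $n$ processes a point in a Euclidean space, and fix $\varepsilon>0$. The *approximate agreement* problem [11] is the following:

$$
\boxed{\ \text{Output points in the convex hull of the inputs, any two at distance at most }\varepsilon.\ }\tag{1.1}
$$

The cost of an algorithm is the largest number of reads and writes made by one process.

This cost should depend on how much the inputs disagree, that is, on their diameter $S$, which is called their *spread*. It should not depend on how far they are from the origin. Attiya and Ellen [6] showed that such an algorithm must pay for the number of processes. They proved that the optimal cost lies between

$$
\Omega\!\left(\frac{\sqrt{\log n}}{\log\log n}\right)\qquad\text{and}\qquad O\big(\log n\,(\log n+\log(S/\varepsilon))\big).\tag{1.2}
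$$

These bounds are far apart even for real inputs and constant $S/\varepsilon$.

The lower bound in (1.2) comes from a simpler task, introduced by Aspnes and Ellen [5]. In a *conflict detector*, every process has one of $m$ possible inputs and either passes or fails:

$$
\boxed{\ \text{If all inputs are equal, nobody fails. Two processes with different inputs never both pass.}\ }\tag{1.3}
$$

They determined its complexity for anonymous processes. In that setting a scheduler can hide a write by having a clone of the reader overwrite it. Identifiers eliminate clones, and with identifiers and unbounded inputs their bounds were $\Omega(\sqrt{\log n}/\log\log n)$ and $O(\log n)$.

We replace clones with other executions. We maintain many executions, all with the same input, that do not see one another. When one is about to read a register that a second has written, we rewind the second to the moment before that write and merge the two. The postponed write is performed just before the read, so it hides anything that a third execution has written there. A maximal matching decides which executions to merge, and each step costs only a constant fraction of them. This gives an $\Omega(\log n)$ bound. For small $m$, we weight the executions and randomize the times at which registers may be used.

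To improve the upper bound, we separate the search for the scale of the inputs from the contraction at a known scale. In fixed dimension, only the search needs identifiers. The resulting *gate-and-shrink protocol* (GASP) pays for $n$ and for $S/\varepsilon$ additively. It is optimal whenever the dimension or the ratio $S/\varepsilon$ is bounded. When both grow, we improve both bounds in (1.2), but a gap can remain.

## 2 Assumptions and Notation

There are $n\ge2$ deterministic processes with identifiers $1,\dots,n$. They communicate through atomic multi-writer registers with fixed initial contents. We restrict neither the number of registers nor their size. A *step* is one read or one write, and local computation is free. An *execution* is any interleaving of steps from the initial configuration. Its *inputs* are those of the processes that participate in it. An algorithm is *wait-free* if every process returns after finitely many of its own steps. A process is *poised* to perform the step that it would take next.

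Inputs to (1.1) lie in a real Hilbert space $\mathcal X$ of dimension $d\in\{1,2,\dots,\infty\}$. The algorithm knows $n$ and $\varepsilon$, but not the spread. We let $T(S)$ be the supremum of the number of steps taken by one process, over all executions whose inputs have diameter at most $S$.

Logarithms have base 2 unless indicated otherwise. We write

$$
\ell:=\log(2+S/\varepsilon),\qquad \lambda(x):=\frac{\log(x+2)}{\log\log(x+2)}\quad(x\ge2).
$$

For a measure $a$ on a finite set, $|a|$ is its total mass, and $\|\cdot\|_1$ is the $\ell_1$ norm. Table 2 lists our symbols.

## 3 The GASP Algorithm

GASP is built from three subroutines. Every invocation in the program text has its own registers, which are initially empty and are shared by the processes that reach that invocation.

**Collect** uses a complete binary tree. Each internal node has two registers, one for each child. A process supplies a point $x$ and a leaf, sets $U:=\{x\}$, and climbs to the root. At each node it writes $U$ to the register of the child it came from, reads the other register, and adds the points found there to $U$. It returns $U$.

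**Gate$(w)$** tests whether the points are already close together. A process calls Collect on a tree of height $\lceil\log n\rceil$, with its identifier as its leaf. It *passes* if $\operatorname{diam}U\le w$, and it *fails* otherwise. It then uses two registers, $P$ and $F$:

- A process that passes writes $x$ to $P$ and then reads $F$. It *commits* if $F$ is empty.
- A process that fails writes $1$ to $F$ and then reads $P$. If $P$ is nonempty, it replaces $x$ with the point read.

**Shrink$(D)$** contracts points whose diameter is at most $D$. A process calls Collect and returns the center of the smallest ball containing $U$. If $\lceil\log n\rceil\le6d$, the tree has height $\lceil\log n\rceil$, and the leaf is the identifier of the process.

Otherwise the tree has height $6d$, and the leaf depends only on $x$. Put $\eta:=D/20$ and fix a maximal $\eta$-separated subset of $\mathcal X$, which we call the net. By comparing volumes, we see that a ball of radius $22\eta$ contains at most $45^d\le2^{6d}$ net points. We can therefore color the net greedily with the leaves, so that distinct net points within distance $22\eta$ have different colors. A process uses the color of a net point nearest to $x$.

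Gate takes $g:=2\lceil\log n\rceil+2$ steps, and Shrink takes $h:=2\min\{\lceil\log n\rceil,6d\}$ steps.

> **Algorithm 1 (GASP).** Let $x$ be the input of the process. For $j=0,1,2,\dots$, put $k_j:=2^j\lceil g/h\rceil$ and $w_j:=2^{k_j}\varepsilon$, and run the following stage.
>
> 1. **Gate:** update $x$ with Gate$(w_j)$.
> 2. **Shrink:** set $D:=2w_j$. While $D>\varepsilon$, update $x$ with Shrink$(D)$ and multiply $D$ by $0.9$.
> 3. **Decide:** if the process committed in Step 1, output $x$ and stop.

A process runs Step 2 whether or not it committed. This keeps the processes that continue close to those that stop.

**Theorem 3.1 (Step complexity of approximate agreement).** *Let $n\ge2$, $\varepsilon>0$, and $1\le d\le\infty$.*

1. ***Upper bound.*** *GASP solves (1.1), and*
$$T(S)=O\big(\log n+\min\{d,\log n\}\cdot\ell\big)$$
*with an absolute implied constant.*
2. ***Lower bound.*** *Every wait-free algorithm for (1.1) satisfies*
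$$T(0)>\log_3(n/2)\qquad\text{and}\qquad T(S)\ge\tfrac12\log_3(S/\varepsilon)\quad(S>0).$$

*Consequently, the optimal cost is $\Theta(\log n+\ell)$ whenever $d=O(1)$ or $S/\varepsilon=O(1)$.*

The dependence on $n$ in Part 2 follows from our second theorem.

**Theorem 3.2 (Conflict detectors).** *Let $n\ge2$ and $2\le m\le\infty$. Suppose that an algorithm solves (1.3), and that each process returns within $t$ of its own steps whenever all inputs are equal. Then $t\ge1$, and the following hold.*

1. ***Many values.*** *If $n\ge2\cdot3^t$, then $m\le\big(2(t+1)^2\big)^{2^{t+1}}$.*
2. ***Any number of values.*** *$\min\{m,n\}\le2\,(192t^2)^{2t}$.*

Section 7 proves Theorem 3.1 and Part 1 of Theorem 3.2. Appendix A proves Part 2.

## 4 Connections with Other Results

| Problem | Previous lower bound | Previous upper bound | This paper |
|---|---|---|---|
| (1.1), fixed $d$ | $\Omega(L_n+\ell)$ | $O(\log^2n+\ell\log n)$ | $\Theta(\log n+\ell)$ |
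| (1.1), any $d$, $S/\varepsilon=O(1)$ | $\Omega(L_n)$ | $O(\log^2n)$ | $\Theta(\log n)$ |
| (1.1), any $d$ and $S$ | $\Omega(L_n+\ell)$ | $O(\log^2n+\ell\log n)$ | $\Omega(\log n+\ell)$ and $O(\log n+\min\{d,\log n\}\ell)$ |
| (1.3), $m=\infty$ | $\Omega(L_n)$ | $O(\log n)$ | $\Theta(\log n)$ |
| (1.3), $m=n$ | $\Omega(L_n)$ | $O(\lambda(n))$ | $\Theta(\lambda(n))$ |

**Table 1.** Comparison with the best earlier bounds known to us [5, 6, 15]. Here $L_n:=\sqrt{\log n}/\log\log n$.

### 4.1 Approximate Agreement

For real inputs, Moran [17] achieved $O(n\log(S/\varepsilon))$ steps. Schenk [18] achieved $O(\log(M/\varepsilon))$ steps, where $M$ is the largest magnitude of an input. Attiya and Ellen [6] obtained the bounds (1.2). Both the recursion over identifiers and the reduction from conflict detection appear in their work. The $\Omega(\log(S/\varepsilon))$ lower bound goes back to Herlihy [15]; we include a short proof for completeness.

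Collect provides a *common core*, a notion familiar from message passing [10]. Függer and Nowak [13] showed that intersecting views allow contraction at a rate independent of the dimension. Melnyk [16] used centers of smallest enclosing balls for this purpose. The two-register ending of Gate follows the conversion of conflict detectors into adopt-commit objects in [5].

### 4.2 Conflict Detectors

Aspnes and Ellen [5] proved a lower bound of $\Omega(\min\{\lambda(m),L_n\})$ for processes with identifiers. We use their upper bound as a black box in Sections 5 and 6.

**Theorem 4.1 ([5]).** *For finite $m$, problem (1.3) has a deterministic wait-free solution from registers in which every process takes $O(\min\{\lambda(m),\log n\})$ steps.*

### 4.3 Covering Arguments

Hiding information with a poised write is due to Burns and Lynch [9], and clones were used by Fich, Herlihy, and Shavit [12]. Round-by-round constructions that keep processes invisible to one another are standard for mutual exclusion [4, 7]. Our use of random labels to find two compatible inputs is in the style of the set-pair method of Bollobás [8].

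For leader election, logarithmic and almost logarithmic lower bounds are known under restrictions on contention [2, 3]. Without such restrictions, constant solo step complexity is possible [1]. Theorem 3.2 makes no assumption about contention, and the executions in its proof need not be solo.

## 5 What's New: Adopt-Commit Objects

In an *adopt-commit object* [14], each process returns one of the inputs and either commits or adopts. If all inputs are equal, every process commits. If some process commits to $v$, every process returns $v$.

**Corollary 5.1.** *Fix $c,C>0$. The optimal worst-case step complexity of a deterministic wait-free $m$-valued adopt-commit object is*

1. *$\Theta(\lambda(m))$ if $m\le n^C$;*
2. *$\Theta(\log n)$ if $2^{n^c}\le m\le\infty$;*
3. *between $\Omega(\lambda(n))$ and $O(\log n)$ for every $m\ge n$.*

*Proof.* An adopt-commit object solves (1.3): a process passes if it commits to its own input. Conversely, a conflict detector followed by the two-register ending of Gate is an adopt-commit object, by Proposition B.2. Theorem 3.2 gives

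$$
t=\Omega\big(\lambda(\min\{m,n\})+\min\{\log n,\log\log m\}\big),\tag{5.1}
$$

which implies all three lower bounds. The upper bounds for finite $m$ follow from Theorem 4.1. For $m=\infty$, run Collect with identifiers as leaves and pass if $|U|=1$. This solves (1.3) by Proposition B.1. ∎

## 6 What's New: Inputs of Bounded Magnitude

A known bound on the inputs can make the gate cheaper.

**Corollary 6.1.** *Fix $d<\infty$. Suppose that all inputs are known to have norm at most $M\ge2\varepsilon$, and put $m:=\lfloor M/\varepsilon\rfloor+1$. For $0\le S\le2M$, the optimal cost of (1.1) is*

$$
O\big(\min\{\lambda(m),\log n\}+\ell\big)\qquad\text{and}\qquad\Omega\big(\lambda(\min\{m,n\})+\min\{\log n,\log\log m\}+\ell\big).
$$

*In particular, it is $\Theta(\lambda(M/\varepsilon)+\ell)$ when $M/\varepsilon\le n^{O(1)}$.*

*Proof.* The ball of radius $M$ contains $m$ points at mutual distance at least $2\varepsilon$. The lower bound follows from the reduction in Section 7.3, inequality (5.1), and Proposition B.4.

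For the upper bound, we give a second implementation of Gate$(w)$, where $w\ge\varepsilon$. For $b=0,\dots,d$, let grid $b$ consist of the half-open cubes whose boundaries, in every coordinate, lie in $2w(b+(d+1)\mathbb Z)$. At most $(m+2)^d$ cubes of one grid meet the ball. For each $b$ in turn, a process runs the detector of Theorem 4.1 on the name of its current cube, followed by the two-register ending. It commits if it commits for some $b$. The cost is $O(\lambda(m))$.

Suppose that the points have diameter at most $w$. The range of each coordinate then contains at most one element of $2w\mathbb Z$. Hence one of the $d+1$ grids has all the points in a single cube, and every process commits.

Suppose instead that some process commits for grid $b$. By Proposition B.2, all points lie in one cube from then on, and so their diameter is at most $2(d+1)\sqrt d\,w$. Start Step 2 of GASP from this value of $D$. The analysis of Section 7.4 applies with constants depending on $d$, and we use whichever gate is cheaper. ∎

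## 7 Proof in the Unbounded Case

### 7.1 Traces

Fix an algorithm as in Theorem 3.2. If $t=0$, every process passes without taking a step, contrary to (1.3). So $t\ge1$. By adding reads of an unused register, we may assume that every process takes *exactly* $t$ steps before returning whenever all inputs are equal.

**Notation.** An *event* has a time $s\in\{1,\dots,t\}$ and one of three forms:

1. a *write* by one process;
2. a *bare read* by one process;
3. a *covered read*, in which one process writes a register and another process immediately reads it.

The first and third forms both count as *writing* the register at time $s$. The *schedule* of a set of events lists them by increasing time. Within one time, bare reads come first. Remaining ties are broken by the identifier of the process that takes the last step of the event.

Two sets of processes, each with a set of events, are *compatible* if

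- they have no process in common, and
- neither has a bare read, at some time $s$, of a register that the other writes at a time less than $s$.

For an input $v$, we define *$v$-traces* recursively. A trace has processes, all with input $v$, together with events, a *lead* process, and a *depth*. A trace of depth $0$ is a single process with no events. Let $G$ have depth $j<t$, and consider the step that its lead is poised to take after the schedule of $G$. We say that $G$ itself is poised to take this step. The following are traces of depth $j+1$ with the same lead.

- If $G$ is poised to write, then $G^{\mathrm W}$ adds this write at time $j+1$.
- If $G$ is poised to read, then $G^{\mathrm R}$ adds this step as a bare read at time $j+1$.
- Suppose that $G$ is poised to read $r$, and that $H$ is a $v$-trace of depth less than $j$ that is compatible with $G$ and poised to write $r$. Then $G*H$ has the processes and events of both, and a covered read of $r$ at time $j+1$ made by the two leads.

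We call $G$, and $H$ when present, the *parents* of the new trace. A trace remembers its parents and counts as one of its own *ancestors*. By induction, a trace of depth $j$ has at most $2^j$ processes and at most $2^j-1$ events, and its lead takes exactly $j$ steps.

Two lemmas drive the argument. We prove them after showing how they are used.

**Lemma 7.1 (Interleaving).** *The schedule of every trace is an execution. If two traces, possibly with different inputs, are compatible, then the schedule of their union is an execution. In it, each process takes the same steps and reads the same values as in its own trace.*

**Lemma 7.2 (One more step).** *If there are $N$ pairwise compatible $v$-traces of depth $j<t$, then there are at least $N/3$ pairwise compatible $v$-traces of depth $j+1$.*

The lead of a trace of depth $t$ passes, because all inputs in that trace are equal. Thus Lemma 7.1 and (1.3) imply that

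$$
\text{no }v\text{-trace of depth }t\text{ is compatible with a }v'\text{-trace of depth }t\text{ for }v'\ne v.\tag{7.1}
$$

### 7.2 Proof of Theorem 3.2, Part 1

Let $n\ge2\cdot3^t$ and $\pi:=(2(t+1)^2)^{-2^{t+1}}$. Suppose that $m>1/\pi$, and restrict attention to a finite set of more than $1/\pi$ inputs. For each input $v$, apply Lemma 7.2 a total of $t$ times, starting from the $n$ traces of depth $0$. We obtain two compatible $v$-traces $G_v$ and $H_v$ of depth $t$.

Give every process a label in $\{\text{left},\text{right}\}$. Give every register accessed by these traces a label in $\{1,\dots,t,\infty\}^2$. Choose all labels independently and uniformly. Say that $v$ *fits* if both of the following hold:

- The processes of $G_v$ are labeled left, and those of $H_v$ are labeled right.
- Every register accessed by $G_v$ or $H_v$ is labeled $(s,s')$, where $s$ and $s'$ are the first times at which $G_v$ and $H_v$ write it. Here $\infty$ means never.

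These conditions involve at most $2^{t+1}$ processes and $2^{t+1}$ registers, so $v$ fits with probability at least $\pi$. The expected number of inputs that fit exceeds one. Hence some labeling is fitted by two inputs $v\ne v'$.

We claim that $G_v$ and $H_{v'}$ are compatible. Their processes have different labels, so they have none in common. Suppose that $G_v$ has a bare read of $r$ at time $s$ and that $H_{v'}$ writes $r$ before time $s$. Since $v'$ fits, the second coordinate of the label of $r$ is less than $s$. Since $v$ fits, $H_v$ also writes $r$ before time $s$, although it is compatible with $G_v$. This is impossible. Bare reads of $H_{v'}$ are handled in the same way, using the first coordinate. The claim follows, and it contradicts (7.1). ∎

It remains to prove the two lemmas.

*Proof of Lemma 7.1 (interleaving).* We first show that the second statement holds whenever the two separate schedules are executions. The ordering rule depends only on the events, so the schedule of the union is a merge of these two schedules. Proceed by induction along it. It suffices to check that every read returns its original value.

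A covered read returns the value written immediately before it, as it did originally. A bare read at time $s$ is preceded only by writes with times less than $s$. By compatibility, all such writes to its register belong to its own trace. It therefore sees the same last write as before, or the initial value if there is none.

The first statement follows by induction on depth. The schedules of $G^{\mathrm W}$ and $G^{\mathrm R}$ append a poised step to the schedule of $G$. The schedule of $G*H$ appends two poised steps to the schedule of the union of $G$ and $H$. ∎

*Proof of Lemma 7.2 (one more step).* Join two of the given traces by an edge if one is poised to read a register that the other has written. Take a maximal matching in this graph.

**The matching has at least $N/3$ edges.** Consider a matched pair in which $G$ is poised to read $r$ and $H$ has written $r$. That write was made by the lead of an ancestor $H'$ of $H$ that is poised to write $r$ and has depth less than $j$. The processes and events of $H'$ are among those of $H$, so $H'$ is compatible with $G$. Form $G*H'$.

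The traces formed from different edges have disjoint processes. Their old events come from pairwise compatible traces. Their new events contain no bare reads, and the new writes occur after every bare read. They are therefore pairwise compatible.

**The matching has fewer than $N/3$ edges.** More than $N/3$ traces are unmatched, and no edge joins two of them. Keep only these traces, and extend each by its write or its bare read. A new bare read accesses a register that no other kept trace writes before time $j+1$. A new write has time $j+1$, and no bare read has a larger time. So the extensions are pairwise compatible. ∎

### 7.3 Proof of Theorem 3.1, Part 2

Restrict an algorithm for (1.1) to a set of inputs at mutual distance at least $2\varepsilon$, and let a process pass if its output equals its input. If all inputs are equal, their convex hull is a point, so nobody fails. Two processes with different inputs cannot both pass, because their outputs are within distance $\varepsilon$. We obtain a conflict detector with $t=T(0)$, unless $T(0)=\infty$, in which case there is nothing to prove.

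The space $\mathcal X$ contains an infinite set of such inputs. Part 1 of Theorem 3.2 therefore gives $n<2\cdot3^{T(0)}$. The second inequality is Proposition B.4. ∎

### 7.4 Proof of Theorem 3.1, Part 1

Propositions B.2 and B.3 establish the following properties.

- Gate and Shrink always return points in the convex hull of the points supplied to them.
- If the points supplied to Gate$(w)$ have diameter at most $w$, every process commits.
- If any process commits in Gate$(w)$, all points returned by that invocation have diameter at most $2w$.
- If the points supplied to Shrink$(D)$ have diameter at most $D$, those returned have diameter at most $0.9D$.

**Correctness.** The first property keeps every point in the convex hull of the inputs. Let $j$ be the smallest index of a stage in which some process commits. By the last two properties, the points obtained at the end of stage $j$ have diameter at most $\varepsilon$. No process outputs in an earlier stage. Every output in stage $j$ or later lies in the convex hull of these points, which has the same diameter.

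**Step count.** Since $0.9^7<1/2$, stage $j$ calls Shrink at most $7(k_j+1)\le14k_j$ times. Since $g\le hk_j$, the stage costs at most $15hk_j$ steps.

Let $J$ be the first index with $w_J\ge S$. Every process that completes stage $J$ commits and stops. Either $J=0$, or $k_J=2k_{J-1}<2\log(S/\varepsilon)$. Hence

$$
T(S)\le15h\sum_{j\le J}k_j\le30h\max\{\lceil g/h\rceil,2\ell\}=O(g+h\ell).\qquad∎
$$

## 8 Future Work

Two gaps remain. The first occurs when $d$ and $S/\varepsilon$ both grow. In infinite dimension, we know only that the cost of (1.1) lies between $\Omega(\log n+\ell)$ and $O(\ell\log n)$. We do not know whether each additional bit of accuracy can be obtained in a constant number of steps.

The second concerns conflict detectors with $m$ between $n^{\omega(1)}$ and $2^{n^{o(1)}}$. In this range, (5.1) and Theorem 4.1 can differ by a factor of order $\log\log n$.

GASP also stores sets of up to $n$ points in one register. It would be useful to attain the same bounds, in every dimension, with registers that hold a constant number of points. The lower bounds hold for registers of any size.

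# Appendix

## A Proof in the Bounded Case

We prove Part 2 of Theorem 3.2. The argument of Section 7 constructs the traces first and then guesses a label for each of their registers. This is expensive, because a trace can access exponentially many registers. Here we choose random marks first and construct traces that respect them.

**Notation.**

1. **The constants.** Put
$$\gamma:=\frac1{4t},\qquad\theta:=\frac1{8t},\qquad K:=192t^2,\qquad B_j:=K^{j+1}.$$
Suppose, for a contradiction, that $\min\{m,n\}>2K^{2t}$. We may take $m$ finite. There are then finitely many traces, and they access finitely many registers.

2. **The tags.** Every bare read now carries one of two tags, *blank* or *private*. Thus $G^{\mathrm R}$ is replaced by two distinct traces, $G^{\mathrm{blank}}$ and $G^{\mathrm{priv}}$. Tags affect neither schedules nor compatibility.

3. **The marks.** For every register $r$ and time $s\le t$, independently choose $\xi(r,s)\in\{\mathsf W,\mathsf R,\varnothing\}$ with probabilities $\gamma,\gamma,1-2\gamma$. All inputs use the same marks. Let $\chi_{j,r}$ be the indicator that $r$ has no mark $\mathsf W$ at times $1,\dots,j$.

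4. **The measures.** Fix an input $v$. We define a measure $\mu_j$ on the $v$-traces of depth $j$. The measure $\mu_0$ gives weight one to each of the $n$ traces of depth $0$. Given $\mu_0,\dots,\mu_j$ with $j<t$, let

   - $a_{j,r}$ be the restriction of $\mu_j$ to the traces poised to read $r$;
   - $b_{j,r}$ be its restriction to the traces poised to write $r$ if $\xi(r,j+1)=\mathsf W$, and zero otherwise;
   - $c_{j,r}:=\sum_{i<j}b_{i,r}$ and $x_{j,r}:=|a_{j,r}|+|c_{j,r}|$.

   For a trace $G$ of depth $j$ that is poised to access $r$, give the applicable extensions the weights

$$
\begin{aligned}
\mu_{j+1}(G^{\mathrm W})&:=\theta\,b_{j,r}(G),\\
\mu_{j+1}(G^{\mathrm{blank}})&:=\theta\,a_{j,r}(G)\,\chi_{j,r}\,\mathbf 1\{\xi(r,j+1)=\mathsf R\},\\
\mu_{j+1}(G^{\mathrm{priv}})&:=\theta\,a_{j,r}(G)\,(1-x_{j,r}/B_j)_+,\\
\mu_{j+1}(G*H)&:=\theta\,\frac{a_{j,r}(G)\,c_{j,r}(H)}{B_j+x_{j,r}}\qquad(G,H\text{ compatible}).
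\end{aligned}\tag{A.1}
$$

The measure $\mu_j$ depends only on marks with times at most $j$. Put $\mu:=\sum_{j\le t}\mu_j$, and call a trace *live* if its weight is positive. All ancestors of a live trace are live.

If a live trace writes $r$ at time $s$, it has an ancestor in the support of $b_{i,r}$ for some $i<s$. In particular, $r$ has a mark $\mathsf W$ at a time at most $s$. So no live trace, for any input, has a blank read of $r$ at a later time.

Say that $G$ is *exposed* to $H$ if they share a process, or if $G$ has a private read of a register that $H$ writes at an earlier time. The last paragraph shows that

$$
\text{two live traces are incompatible only if one is exposed to the other.}\tag{A.2}
$$

The first of the next two lemmas controls exposure. The second shows that the readers cannot concentrate on registers that have a mark $\mathsf W$ but few available writers. Their proofs come at the end of this appendix.

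**Lemma A.1 (Weight bounds).** *For every input and every choice of marks, the following hold.*

1. *The traces containing a given process have total weight at most $2$. In particular, $|\mu|\le2n$.*
2. *The traces with a private read of a given register have total weight at most $K^t/4$.*
3. *A live trace of depth $i$ is exposed to traces with the same input of total weight at most $3K^i$.*

**Lemma A.2 (Readers can advance).** *For all $j<t$ and all $r$,*

$$
\mathbb E|a_{j,r}|\le\tfrac32\,\mathbb E\big[\chi_{j,r}|a_{j,r}|\big]+\mathbb E\min\{|a_{j,r}|,|c_{j,r}|\}.
$$

**The expected weight.** Put $N_j:=\mathbb E|\mu_j|$. We show by induction that

$$
N_{j+1}\ge\frac2K\,N_j\qquad(0\le j<t).\tag{A.3}
$$

For $A,C\ge0$, $B>0$, and $x:=A+C$, we have

$$
A(1-x/B)_++\frac{AC}{B+x}\ge\frac16\min\{A,C\}.
$$

Indeed, if $x\le B/2$, the first term is at least $A/2$. Otherwise $B+x<3x$, and $AC/x\ge\min\{A,C\}/2$. Summing (A.1) therefore gives

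$$
\frac{|\mu_{j+1}|}{\theta}\ge\sum_r\Big(|b_{j,r}|+\chi_{j,r}|a_{j,r}|\,\mathbf 1\{\xi(r,j+1)=\mathsf R\}+\tfrac16\min\{|a_{j,r}|,|c_{j,r}|\}\Big)-Z_j,\tag{A.4}
$$

where $Z_j$ is the sum of $a_{j,r}(G)c_{j,r}(H)/(B_j+x_{j,r})$ over all $r$ and all incompatible pairs $(G,H)$.

Each pair contributes for at most one register. By (A.2), we may charge it to a member that is exposed to the other. Part 3 of Lemma A.1 then yields

$$
Z_j\le\frac1{B_j}\sum_{i\le j}3K^i|\mu_i|=\frac3K\sum_{i\le j}K^{i-j}|\mu_i|.
$$

The induction hypothesis gives $N_i\le(K/2)^{j-i}N_j$ for $i\le j$. Thus

$$\mathbb EZ_j\le\frac{6N_j}K\le\frac{N_j}{12t}.$$

The marks at time $j+1$ are independent of $\mu_j$ and $\chi_{j,r}$. So the first terms in the sum (A.4) contribute, in expectation, $\gamma$ times the expected weight of the traces poised to write. Since $2\gamma/3\le1/6$, Lemma A.2 shows that the other two terms contribute at least $(2\gamma/3)\,\mathbb E|a_{j,r}|$ for each $r$. Every trace of depth $j$ is poised to read or to write, and so

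$$
N_{j+1}\ge\theta\Big(\frac{2\gamma}3-\frac1{12t}\Big)N_j=\frac{N_j}{96t^2}=\frac2K\,N_j.
$$

This proves (A.3).

**Two compatible inputs.** Let $\beta:=(2/K)^t$. We have $\mathbb E|\mu_t|\ge\beta n$ and $|\mu_t|\le2n$. Hence, with probability at least $\beta/4$,

$$
|\mu_t|\ge\beta n/2>(2K)^t.
$$

This holds for each input, and $m\beta/4>1$. Therefore some choice of marks gives two inputs $v\ne v'$ whose measures at depth $t$ have masses $Q,Q'>(2K)^t$.

The product of these measures has mass $QQ'$. A trace has at most $2^t$ processes and writes at most $2^t$ registers. By Parts 1 and 2 of Lemma A.1:

- the pairs that share a process have weight at most $2^{t+1}Q$;
- the pairs in which one trace privately reads a register written by the other have weight at most $2^t(K^t/4)(Q+Q')$.

By (A.2), the incompatible pairs have total weight at most

$$
2^t(2+K^t/2)\max\{Q,Q'\}\le(2K)^t\max\{Q,Q'\}<QQ'.
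$$

So some pair is compatible, contradicting (7.1). This proves Part 2 of Theorem 3.2, subject to the two lemmas.

*Proof of Lemma A.1 (weight bounds).* For a set $\mathcal A$ of traces, let $\widehat{\mathcal A}$ be the set of traces with an ancestor in $\mathcal A$. By (A.1), the traces of depth $j+1$ that have a given parent $G$, in either role, have total weight at most $3\theta\mu(G)$. Hence $u_j:=\sum_{i\le j}\mu_i(\widehat{\mathcal A})$ satisfies

$$u_0=\mu_0(\mathcal A),\qquad u_{j+1}\le(1+3\theta)u_j+\mu_{j+1}(\mathcal A).$$

Since $(1+3\theta)^t\le e^{3/8}<2$, we obtain

$$
\mu(\widehat{\mathcal A})\le2\mu(\mathcal A).\tag{A.5}
$$

For Part 1, let $\mathcal A$ consist of one trace of depth $0$.

For Part 2, let $\mathcal A$ consist of the traces formed by adding a private read of $r$. Those of depth $j+1$ have total weight $\theta|a_{j,r}|(1-x_{j,r}/B_j)_+\le\theta B_j$. Thus (A.5) gives the bound $2\theta tK^t=K^t/4$.

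For Part 3, first apply (A.5) to the support of $c_{i,r}$. This shows that the traces that write $r$ at a time at most $i$ have total weight at most $2|c_{i,r}|$.

Now use induction on depth. Depth $0$ follows from Part 1. Adding a write or a blank read does not change the set of traces to which a trace is exposed. A private read of $r$ at time $i+1$ receives positive weight only if $|c_{i,r}|<B_i$, so it raises the bound to at most $3K^i+2K^{i+1}\le3K^{i+1}$. Finally, $G*H$ is exposed only to traces to which $G$ or $H$ is exposed. These have total weight at most $6K^i\le3K^{i+1}$. ∎

*Proof of Lemma A.2 (readers can advance).* Fix $j$ and $r$. We compare the marks with modified marks under which $r$ is not written up to time $j$.

**A Lipschitz estimate.** Let $a$ and $c$ be nonnegative measures, let $B>0$, and put $x:=|a|+|c|$. We claim that both maps

$$
(a,c)\mapsto a\,(1-x/B)_+\qquad\text{and}\qquad(a,c)\mapsto\frac{a\otimes c}{B+x}\tag{A.6}
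$$

are $2$-Lipschitz in $\ell_1$. Move along a line segment with speed $\sigma:=\|\dot a\|_1+\|\dot c\|_1$, so that $|\dot x|\le\sigma$. Almost everywhere, the derivative of the first map has norm at most $\sigma+\mathbf 1\{x<B\}|a|\sigma/B\le2\sigma$. The derivative of the second has norm at most

$$
\frac{\|\dot a\|_1|c|+|a|\,\|\dot c\|_1}{B+x}+\frac{|a||c|\sigma}{(B+x)^2}\le2\sigma.
$$

This proves the claim. Restricting the second map to compatible pairs preserves the bound, because compatibility does not depend on the measures or the marks.

**Erasing marks.** Suppose that the first mark $\mathsf W$ of $r$ occurs at time $s\le j$. Replace $\xi(r,s),\dots,\xi(r,j)$ by $\varnothing$, and use primes for the resulting quantities. With $\omega:=|c_{j,r}|$, we claim that

$$
\|\mu_j-\mu_j'\|_1\le\omega.\tag{A.7}
$$

Let $\delta_i:=\sum_{k\le i}\|\mu_k-\mu_k'\|_1$, so that $\delta_0=0$. For $i<j$ and a register $q$, put

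$$
\Delta_{i,q}:=\|a_{i,q}-a_{i,q}'\|_1+\|b_{i,q}-b_{i,q}'\|_1+\|c_{i,q}-c_{i,q}'\|_1.
$$

The factor $\chi_{i,q}\mathbf 1\{\xi(q,i+1)=\mathsf R\}$ is the same for both choices of marks. This is clear if $q\ne r$ or $i+1<s$. In the remaining case, it is zero for both. By (A.1) and (A.6), it follows that

$$
\|\mu_{i+1}-\mu_{i+1}'\|_1\le5\theta\sum_q\Delta_{i,q}.
$$

Apart from $b_{i,r}-b_{i,r}'$ and $c_{i,r}-c_{i,r}'$, the differences in this sum are restrictions of $\sum_{k\le i}(\mu_k-\mu_k')$ to pairwise disjoint sets of traces. For the two exceptions, we have $b_{i,r}'=c_{i,r}'=0$ and $|b_{i,r}|+|c_{i,r}|\le\omega$. Hence $\sum_q\Delta_{i,q}\le\delta_i+\omega$, and

$$
\delta_{i+1}+\omega\le(1+5\theta)(\delta_i+\omega).
$$

Thus $\delta_j\le(e^{5/8}-1)\omega\le\omega$, which proves (A.7).

**Averaging.** For $1\le s\le j$ and arbitrary marks, let $Y_s$ be the value of $\chi_{j,r}|a_{j,r}|$ computed after replacing $\xi(r,s),\dots,\xi(r,j)$ by $\varnothing$. Then $Y_s$ is independent of these marks. They are all equal to $\varnothing$ with probability at least $1-2\gamma t=1/2$, and on that event $Y_s=\chi_{j,r}|a_{j,r}|$. Therefore

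$$
\mathbb EY_s\le2\,\mathbb E\big[\chi_{j,r}|a_{j,r}|\big].\tag{A.8}
$$

If the first mark $\mathsf W$ of $r$ is at time $s\le j$, then (A.7) gives $|a_{j,r}|\le Y_s+|c_{j,r}|$. Since $Y_s\ge0$, we may replace $|c_{j,r}|$ here by $\min\{|a_{j,r}|,|c_{j,r}|\}$. If $r$ has no such mark, then $\chi_{j,r}=1$. In all cases,

$$
|a_{j,r}|\le\chi_{j,r}|a_{j,r}|+\sum_{s=1}^j\mathbf 1\{\xi(r,s)=\mathsf W\}\,Y_s+\min\{|a_{j,r}|,|c_{j,r}|\}.
$$

By independence and (A.8), the middle term has expectation at most

$$2\gamma t\,\mathbb E\big[\chi_{j,r}|a_{j,r}|\big]=\tfrac12\,\mathbb E\big[\chi_{j,r}|a_{j,r}|\big].$$

Taking expectations proves the lemma. ∎

## B Auxiliary Results

### B.1 Properties of the Subroutines

**Proposition B.1 (Collect).** *In any execution, every returned set consists of supplied points and contains the caller's point. Moreover, there is a leaf such that every returned set contains a point supplied at that leaf.*

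*Proof.* The first statement is immediate. We prove the second for the sets carried out of each node, by induction on its height. It is trivial at a leaf.

Consider the first write at an internal node, and suppose that it is to the left register. By induction, there is a leaf represented in every set arriving from the left, and hence in every set ever written to the left register. A process arriving from the right writes before it reads. Its read therefore follows the first write and returns one of these sets. So the same leaf is represented in every set carried out of the node. ∎

**Proposition B.2 (Gate).** *After any pass/fail test, the two-register ending has the following properties.*

1. *Every returned point was supplied by some process.*
2. *If nobody fails, every process commits.*
3. *If some process commits, every returned point was supplied by a process that passed.*

*For the test in Gate$(w)$, nobody fails if the supplied points have diameter at most $w$. The points of the processes that pass always have diameter at most $2w$.*

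*Proof.* Parts 1 and 2 are immediate. For Part 3, suppose that $p$ commits. Every process that fails writes $F$ after $p$ reads it, and so reads $P$ after $p$ writes it. It therefore takes a point from $P$, and only processes that pass write there.

Finally, each leaf in Gate belongs to one process. By Proposition B.1, all returned sets $U$ contain a common point, and the point of a process that passes is within $w$ of it. The statement about failure holds because $U$ consists of supplied points. ∎

**Proposition B.3 (Shrink).** *Shrink$(D)$ returns points in the convex hull of the supplied points. If the supplied points have diameter at most $D$, the returned points have diameter at most $0.9D$.*

*Proof.* Let the smallest ball containing $U$ have center $z$ and radius $\rho$. Then $z$ is a convex combination $\sum_i\alpha_iu_i$ of points $u_i\in U$ with $\|u_i-z\|=\rho$. Otherwise, a small move of $z$ toward its projection onto the convex hull of these farthest points would decrease the radius. This proves the first statement.

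Now assume that the supplied points have diameter at most $D$. Two points supplied at the same leaf are within $D/10$ of each other. This is clear when leaves are identifiers. When leaves are colors, their net points are within $D+2\eta=22\eta$ and have the same color. The net points are therefore equal, and the two supplied points are within $2\eta=D/10$.

Let a second process obtain the center $z'=\sum_k\alpha_k'u_k'$ and the radius $\rho'$. Proposition B.1 gives

$$\|z-z'\|\le\rho+\rho'+D/10.$$

Expanding about the two centers gives

$$
D^2\ge\sum_{i,k}\alpha_i\alpha_k'\|u_i-u_k'\|^2=\|z-z'\|^2+\rho^2+\rho'^2.
$$

If $\|z-z'\|>0.9D$, then $\rho+\rho'>0.8D$. The right-hand side would then exceed $(0.81+0.32)D^2$, which is impossible. ∎

### B.2 Two Processes

**Proposition B.4 (after Herlihy [15]).** *If the input domain contains two points at distance $S>0$, then $T(S)\ge\frac12\log_3(S/\varepsilon)$.*

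*Proof.* Give these inputs to processes $p$ and $q$. For a configuration $C$, let $y_p(C)$ be the output of $p$ when it runs alone from $C$, and define $y_q(C)$ likewise. Put $\Gamma(C):=\|y_p(C)-y_q(C)\|$. Initially $\Gamma=S$. Once either process has returned, $\Gamma\le\varepsilon$. It suffices to show that, while neither has returned, we can schedule at least one step and retain a third of $\Gamma$.

A step of a process never changes its own solo output. A read does not change the solo output of the other process. Neither does a write that the other process is poised to overwrite. In these cases, one step preserves $\Gamma$.

In the remaining case, $p$ and $q$ are poised to write different registers. Write $Cp$ for the configuration after the step of $p$, and so on. Then $Cpq=Cqp$, and

$$
y_p(C)=y_p(Cp),\qquad y_q(Cp)=y_q(Cpq),\qquad y_p(Cpq)=y_p(Cq),\qquad y_q(Cq)=y_q(C).
$$

The triangle inequality gives $\Gamma(C)\le\Gamma(Cp)+\Gamma(Cpq)+\Gamma(Cq)$, so one of these three extensions retains a third of $\Gamma$. The two processes can thus be made to take at least $\log_3(S/\varepsilon)$ steps in total. ∎

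| Symbol | Meaning |
|---|---|
| $n,\ m,\ d$ | Number of processes, number of possible inputs, dimension |
| $\varepsilon,\ S,\ M$ | Accuracy, spread, bound on the norm of an input |
| $\ell,\ \lambda(x)$ | $\log(2+S/\varepsilon)$ and $\log(x+2)/\log\log(x+2)$ |
| $T(S)$ | Step complexity on inputs of spread at most $S$ |
| $t$ | Step bound of a conflict detector on equal inputs |
| $g,\ h$ | Costs of Gate and Shrink |
| $G,\ H,\ G*H$ | Traces, and their merge through a covered read |
| $\xi(r,s)$ | Mark of register $r$ at time $s$ |
| $\chi_{j,r}$ | Indicator that $r$ has no mark $\mathsf W$ up to time $j$ |
| $\mu_j$ | Measure on traces of depth $j$ |
| $a_{j,r},\ b_{j,r},\ c_{j,r}$ | Readers, permitted writers, and earlier permitted writers of $r$ |

**Table 2.** Symbols.
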